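\documentclass[12pt]{amsart}

\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}

\theoremstyle{definition}
\newtheorem{definition}{Definition}

\def\eps{\varepsilon}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cF{{\mathcal F}}
\def\cK{{\mathcal K}}
\def\cN{{\mathcal N}}
\def\cR{{\mathcal R}}
\def\cS{{\mathcal S}}
\def\cU{{\mathcal U}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[On the height of the algebraic elements of Cantor sets]
{On the height of the algebraic elements of Cantor sets of positive dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11J81, 11J91, 11A63, 11B85}

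\begin{abstract}
We prove that an irrational algebraic number of given degree, whose expansion in a
large base $b$ uses a bounded number of distinct digits, has logarithmic height at
least a power of $b$. We also show that the orbit of an irrational algebraic number
under multiplication by $b$ cannot approach an automatic Cantor set faster than
polynomially. Both results follow from a lifting theorem for the algebraic relations
between values of integer power series, in which no functional equation is assumed.
\end{abstract}

\maketitle

\section{Introduction and results}

For an integer $b\ge 3$ and a proper subset $\cD$ of $\{0,1,\dots,b-1\}$ with at least
two elements, consider the Cantor set
$$
\cC_{b,\cD}=\Bigl\{\sum_{n\ge1}\frac{a_n}{b^n}\ ;\ a_n\in\cD \text{ for all } n\ge 1\Bigr\}.
$$
Mahler \cite{Mah} asked whether $\cC_{3,\{0,2\}}$ contains an irrational algebraic
number. The expected answer is no, for every set $\cC_{b,\cD}$, but this is not known
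for any of them.

Much more can be said about thinner sets. Ferenczi and Mauduit \cite{FM} proved that
Sturmian numbers are transcendental. Bugeaud, Kim, Laurent and Nogueira \cite{BKLN}
showed that $0$ and $1$ are the only algebraic points in the Cantor attractor of a
contracted rotation of slope $1/b$, and Luca, Ouaknine and Worrell \cite{LOW} extended
this to algebraic slopes. Adamczewski and Bugeaud \cite{AB} proved that the number
$p(n)$ of blocks of length $n$ in the expansion of an irrational algebraic number grows
faster than linearly. By work of Bugeaud and Evertse \cite{BE}, recently sharpened by
Stephan \cite{St}, it exceeds $n(\log n)^\eta$ infinitely often, for any $\eta<1/2$.
All these results come from the Subspace Theorem and need very long repetitions in the
sequence of digits. A typical point of $\cC_{b,\cD}$ has no such repetitions.

The purpose of this paper is to prove results which assume nothing about the order in
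which the digits appear. We do not settle Mahler's question. We prove that, in a large
base, the expected answer is correct up to a height which is doubly exponential in
$\log b$, and this is enough to obtain new transcendence results in every fixed base.

Below, $h(x)$ is the absolute \emph{logarithmic} Weil height of an algebraic number $x$,
and $\{x\}$ is the fractional part of a real number $x$.

\begin{definition}
A set $\cD$ of digits in base $b$ is of type $(r,A)$ if there are integers
$w_1,\dots,w_r$ in $[-b,b]$ such that every element of $\cD$ can be written
$m_1w_1+\dots+m_rw_r$ with integers $m_j$ in $[-A,A]$.
\end{definition}

Any set of $r$ digits is of type $(r,1)$, and $\{0,1,\dots,A\}$ is of type $(1,A)$.

\begin{theorem}\label{th1}
Let $r,d$ be positive integers and $\eps>0$. There exist $c>0$ and $b_0$ with the
following property. Let $b\ge b_0$ and let $\cD$ be of type $(r,b^c)$. Then every real
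irrational algebraic number $\xi$ of degree at most $d$ with $h(\xi)\le b^c$ satisfies
$$
\dist(\xi,\cC_{b,\cD})>\exp(-b^\eps).
$$
In particular, any irrational algebraic element $\xi$ of $\cC_{b,\cD}$ of degree at
most $d$ satisfies $h(\xi)>b^c$.
\end{theorem}

For $\cD=\{0,1\}$, Liouville's inequality gives $h(\xi)\ge d^{-1}\log(b-1)$, and we know
of no earlier bound of a larger order in $b$. Observe that Theorem \ref{th1} applies to
Cantor sets whose dimension stays above a positive constant as $b$ grows.

A related problem, which Mend\`es France \cite{MF} attributes to Mahler, is to show that
a sequence of $0$'s and $1$'s which is not eventually periodic cannot represent
algebraic numbers in two different bases. Our second result bounds the number of such
bases in terms of the height. Small bases are allowed here.

\begin{theorem}\label{th2}
For every positive integer $d$, there exist $c>0$ and $B_0$ with the following
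property. Let $(a_n)_{n\ge1}$ be a sequence over $\{0,1\}$ which is not eventually
periodic, and let $b_1,\dots,b_m\ge2$ be distinct integers with $b_1\cdots b_m\ge B_0$.
If the numbers $\xi_i=\sum_{n\ge1}a_nb_i^{-n}$ are all algebraic of degree at most $d$,
then
$$
\max_{1\le i\le m}h(\xi_i)>(b_1\cdots b_m)^c .
$$
\end{theorem}

We now fix the base. Removing the first $N$ digits of an algebraic number increases its
logarithmic height by $O(N)$, while grouping the digits by $g$ replaces $b$ by $b^g$.
Theorem \ref{th1} thus allows $N$ to be nearly exponential in $g$. This leads to a
transcendence criterion, which holds in every algebraic base.

\begin{theorem}\label{th3}
Let $\beta$ be an algebraic number with $|\beta|>1$ and let $a_1a_2\dots$ be an infinite
word over a finite set of algebraic numbers. Let $K$ be the field generated by $\beta$
and the letters. Assume that there exist an integer $r$ and sequences of integers
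$g_k\ge1$ and $N_k\ge0$, with
$$
g_k\to\infty \quad\text{and}\quad \frac{\log (N_k+1)}{g_k}\to0,
$$
such that, for every $k$, the word $a_{N_k+1}a_{N_k+2}\dots$ is a concatenation of words
taken from a set of at most $r$ words of length $g_k$. Then $\sum_{n\ge1}a_n\beta^{-n}$
belongs to $K$ or is transcendental.
\end{theorem}

For an integer base, the criterion used in \cite{AB} gives this conclusion when
$N_k=O(g_k)$. Automatic sequences satisfy the assumption with $N_k=0$, so Theorem
\ref{th3} contains the theorem of Adamczewski and Faverjon \cite{AF} on automatic
numbers in algebraic bases.

Here is an example. Let $\mu:0\mapsto01,\ 1\mapsto10$ be the Thue--Morse substitution
and let $2^{j_n}$ be the least power of $2$ exceeding $(\log (n+2))^2$. Then, for
\emph{every} sequence $(x_n)_{n\ge1}$ over $\{0,1\}$, the word
$$
\mu^{j_1}(x_1)\,\mu^{j_2}(x_2)\,\mu^{j_3}(x_3)\dots
$$
is the expansion of a transcendental number in every integer base. Indeed, Theorem
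\ref{th3} applies with $r=2$ and $g_k=2^k$, and the word is not eventually periodic,
since it contains arbitrarily long cube-free factors. For a random choice of $(x_n)$,
the factors repeated in its prefix of length $n$ have length $O((\log n)^3)$, far below
what the Subspace Theorem requires.

Next we turn to Cantor sets arising in dynamics.

\begin{definition}
Let $\sigma$ be a primitive substitution of constant length $q\ge2$ and let $\tau$ be a
map from its alphabet to $\{0,1,\dots,b-1\}$. Call a word \emph{admissible} if it is a
factor of $\sigma^n(x)$ for some letter $x$ and some $n$. Let $X$ be the set of infinite
words all of whose factors are images under $\tau$ of admissible words. If $X$ is
infinite, the set of real numbers in $[0,1]$ whose $b$-ary expansion lies in $X$ is
called an \emph{automatic Cantor set} in base $b$.
\end{definition}

By \cite{AB}, such a set $\cK$ contains no algebraic number. The same proof shows that,
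for an irrational algebraic $\xi$ and any $\eps>0$, the distance from $\{b^n\xi\}$ to
$\cK$ exceeds $e^{-\eps n}$ infinitely often. We replace this exponential bound by a
polynomial one.

\begin{theorem}\label{th4}
Let $\cK$ be an automatic Cantor set in base $b\ge2$ and let $\xi$ be a real irrational
algebraic number. There exists $C$, depending only on $b$, $\cK$ and the degree of
$\xi$, such that
$$
\max_{N\le n\le N^C}\dist(\{b^n\xi\},\cK)\ge N^{-C}
$$
for every sufficiently large $N$.
\end{theorem}

The main step towards Theorems \ref{th1}, \ref{th3} and \ref{th4} is the following
statement. It says that a relation of not too large height between values of
\emph{arbitrary} integer power series of polynomial growth comes from relations which
the series satisfy to a very high order. We write $\mathbf X=(X_1,\dots,X_r)$ and
$\mathbf F=(F_1,\dots,F_r)$.

\begin{theorem}\label{th5}
Let $r,d$ be positive integers and $\eps>0$. There exist $c>0$ and $B_0$ with the
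following property. Let $K\subset L\subset\C$ be number fields with $[L:\Q]\le d$. Let
$\alpha$ be a non-zero element of $K$, put $B=1/|\alpha|$, and assume that
$$
B\ge B_0,\qquad h(\alpha)\le d\log B .
$$
Let $F_1,\dots,F_r$ be series in $\Z[[z]]$ whose coefficients of index $n$ have absolute
value at most $B^c(n+1)^d$, for all $n\ge0$. Let $P\in L[\mathbf X]$ be a polynomial of
degree at most $d$ whose coefficients have logarithmic height at most $B^c$.
\begin{enumerate}
\item[(i)] If $|P(\mathbf F(\alpha))|\le\exp(-B^\eps)$, then $P$ is a linear combination
of polynomials $P_i(\alpha,\mathbf X)$, where $P_i\in\Z[z,\mathbf X]$ and
$\deg_{\mathbf X}P_i\le\deg P$. Moreover, for some $Q$ with $\log B\le Q\le B^\eps$, the
degrees in $z$ and the absolute values of the coefficients of the $P_i$ are at most $Q$,
and the series $P_i(z,\mathbf F(z))$ vanish at $0$ to order at least $Q^{1/\eps}$.
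\item[(ii)] If $P$ has coefficients in $K$, and if $\xi\in L$ satisfies $h(\xi)\le B^c$
and $|P(\mathbf F(\alpha))-\xi|\le\exp(-B^\eps)$, then $\xi$ belongs to $K$.
\end{enumerate}
\end{theorem}

Apart from the value of $c$, the range of heights in Theorem \ref{th5} is best possible.
Indeed, the $n$-th digit of $\xi=b^{-b}(\sqrt2-1)$ in base $b$ is at most $n$, and
$h(\xi)\le b\log b+1$, so (ii) fails when $c>1$. A complete answer to Mahler's question
must therefore use more than a polynomial bound for the digits. Our constants come from
a compactness argument and we have not computed them.

Theorem \ref{th5} is modelled on the lifting theorem of Beukers \cite{Be} for
$E$-functions and on that of Philippon \cite{Ph} and Adamczewski and Faverjon \cite{AF}
for Mahler functions. The restriction to points very close to $0$ is familiar from the
theory of $G$-functions \cite{Bo}. We borrow from the Siegel--Shidlovskii method
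\cite{Sh} the idea of multiplying one relation by all the monomials of large degree, and
from \cite{AF} the use of a regular field extension. In these works, non-vanishing comes
from the differential or functional equation. Here it comes from two results proved in
Section 2. The first is a version for truncated series of Fatou's theorem \cite{Fa},
according to which an algebraic series in $\Z[[z]]$ converging in the unit disc is
rational; see also Harbater \cite{Ha}. The second shows that linear relations between
such series may be chosen with small coefficients.

\section{Arithmetical properties of power series of moderate growth}

We write $\ord F$ for the order of vanishing at $0$ of a power series $F$, and
$\|\pi\|_1$ for the sum of the absolute values of the coefficients of a polynomial
$\pi$. Our first lemma deals with a quotient of integer series which is nearly integral
over $\Z[z]$. The first half of its proof adapts the conductor argument from the theory
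of Fatou rings \cite{Ch}. The second half is an archimedean analogue, in the spirit of
Szeg\H o's extremal problem.

\begin{lemma}\label{lem21}
Let $\varphi=\sum_{j\ge0}c_jz^j$ be in $\Q[[z]]$, let $\pi_1,\dots,\pi_m$ be in $\Z[z]$,
and put $R=1+\|\pi_1\|_1+\dots+\|\pi_m\|_1$. Let $J,N$ be positive integers and $Y\ge2$,
with
\begin{equation}\label{eqN}
N>16J^3\log(mNY^2).
\end{equation}
Assume that
\begin{equation}\label{eqint}
\varphi^m+\pi_1\varphi^{m-1}+\dots+\pi_m\equiv0 \pmod{z^N},
\end{equation}
and that there is a series $G$ in $\Z[[z]]$ with $G(0)\ne0$ such that the first $N$
coefficients of $G,G\varphi,\dots,G\varphi^{m-1}$ are integers of absolute value at most
$Y$. Then $c_0,\dots,c_{J-1}$ are integers, and
$$
c_0^2+\dots+c_{J-1}^2\le 3R^2 .
$$
\end{lemma}

\begin{proof}
Put $\varphi_j=\sum_{i\ge j}c_iz^{i-j}$, so that $\varphi_0=\varphi$ and
\begin{equation}\label{eqshift}
\varphi_j=c_j+z\varphi_{j+1}.
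\end{equation}
The set $\{1,\dots,N\}$ contains $\lfloor N/J\rfloor$ disjoint intervals of $J$
consecutive integers, and \eqref{eqN} gives
\begin{equation}\label{eqblocks}
\lfloor N/J\rfloor\ge \frac N{2J}>8J^2\log(mNY^2).
\end{equation}

We first prove integrality. For $1\le n\le N$, let $M_n$ be the group of series $H$ in
$\Q[[z]]$ such that the first $n$ coefficients of $H,H\varphi,\dots,H\varphi^{m-1}$ are
integers. By \eqref{eqint}, it is stable under multiplication by $\varphi$. The sets
$I_n=\{H(0)\,;\,H\in M_n\}$ form a decreasing chain of ideals of $\Z$, all containing
$G(0)$. This chain has at most $\log_2Y$ strict inclusions. By \eqref{eqblocks}, there
is an $n$ in $[J,N]$ with $I_{n-J+1}=\dots=I_n$. Choose $H$ in $M_n$ such that $H(0)$
generates $I_n$. Then $\varphi_0H$ is in $M_n$. Suppose that $\varphi_jH$ is in
$M_{n-j}$ for some $j<J$. Then $c_jH(0)$ is in $I_{n-j}=I_n$, so $c_j$ is an integer.
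By \eqref{eqshift}, the series $z\varphi_{j+1}H$ is in $M_{n-j}$, and so
$\varphi_{j+1}H$ is in $M_{n-j-1}$ if $j+1<J$. By induction, $c_0,\dots,c_{J-1}$ are
integers.

We now bound their size. For $H$ in $\R[[z]]$ and $0\le n\le N$, let $|H|_n$ be the
Euclidean norm of the vector of its first $n$ coefficients, and put
$$
\langle H\rangle_n^2=|H|_n^2+|H\varphi|_n^2+\dots+|H\varphi^{m-1}|_n^2 .
$$
This defines a Euclidean norm on $\R[[z]]/(z^n)$. It increases with $n$, and
$\langle zH\rangle_n=\langle H\rangle_{n-1}$. By \eqref{eqint}, we have
$|H\varphi^m|_n\le(R-1)\langle H\rangle_n$, whence
\begin{equation}\label{eqop}
\langle\varphi H\rangle_n\le R\,\langle H\rangle_n .
\end{equation}
Let $\mu_n$ be the minimum of $\langle H\rangle_n$ over the series $H$ with $H(0)=1$.
Taking $H=G/G(0)$, we see that $1\le\mu_1^2\le\dots\le\mu_N^2\le mNY^2$. Set
$\eta=1/(2J)$. Since $\log(1+\eta^2)\ge1/(8J^2)$, it follows from \eqref{eqblocks} that
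there is an $n$ in $[J,N]$ with
$$
\mu_n^2\le(1+\eta^2)\,\mu_{n-J+1}^2 .
$$
Choose $H$ with $H(0)=1$ and $\langle H\rangle_n=\mu_n$. Let $0\le j<J$. For the norm
$\langle\cdot\rangle_{n-j}$, the distance from $H$ to the hyperplane of multiples of $z$
is $\mu_{n-j}$. The orthogonal projection of $H$ on this hyperplane has therefore
squared norm
$$
\langle H\rangle_{n-j}^2-\mu_{n-j}^2\le\eta^2\mu_{n-j}^2\le\eta^2\langle H\rangle_{n-j}^2 .
$$
Thus the cosine of the angle between $H$ and a multiple of $z$ is at most $\eta$ in
absolute value, and \eqref{eqshift} gives
$$
\langle\varphi_jH\rangle_{n-j}^2\ge(1-\eta)
\bigl(c_j^2\,\mu_{n-J+1}^2+\langle\varphi_{j+1}H\rangle_{n-j-1}^2\bigr).
$$
Combining these $J$ inequalities with \eqref{eqop}, we get
$$
R^2\mu_n^2\ge\langle\varphi H\rangle_n^2\ge
(1-\eta)^J\mu_{n-J+1}^2\,(c_0^2+\dots+c_{J-1}^2).
$$
Since $(1-\eta)^J\ge1/2$ and $1+\eta^2\le5/4$, the lemma follows.
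\end{proof}

Theorems \ref{th2} and \ref{th5} will be proved by considering a sequence of
counterexamples. The following conventions are in force until the end of Section 3.

Fix a sequence $B=(B_k)_{k\ge1}$ of real numbers tending to infinity and a non-principal
ultrafilter $\cU$ on the positive integers. Numbers, polynomials and series are allowed
to depend on $k$, unless they are said to be \emph{fixed}. We omit the index $k$. An
assertion is said to hold if it holds for all $k$ in some set belonging to $\cU$, and
two objects which are equal in this sense are identified. Finite families of such
objects have a fixed number of members, unless otherwise stated.

\begin{definition}
A non-negative number $Q$ is \emph{moderate} if $Q\le B^\eta$ for every fixed $\eta>0$.
A complex number $x$ is \emph{negligible} if $|x|\le\exp(-B^\eta)$ for some fixed
$\eta>0$.
\end{definition}

Sums and products of moderate numbers are moderate, and $\log B$ is moderate. A number
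which is not moderate exceeds $B^\eta$ for some fixed $\eta>0$, hence exceeds every
moderate number. We regard $+\infty$ as not moderate.

Let $\cS$ be the ring of series $\sum f_nz^n$ in $\Z[[z]]$ for which there are a
moderate $Q$ and a fixed $\kappa$ such that $|f_n|\le Q(n+1)^\kappa$ for all $n\ge0$.
The series in $\cS$ whose order is not moderate form a prime ideal $\cN$. Let $\cA$ be
the field of fractions of $\cS/\cN$. Let $\cR\subset\cS$ be the ring of polynomials
whose degree and coefficients are bounded in absolute value by a moderate number. Since
$\cR\cap\cN=\{0\}$, the field of fractions $\cF$ of $\cR$ is a subfield of $\cA$. These
fields have characteristic zero.

\begin{proposition}\label{prop1}
The field $\cF$ is algebraically closed in $\cA$.
\end{proposition}

\begin{proof}
Let $u\in\cA$ be algebraic over $\cF$. After multiplying $u$ by a non-zero element of
$\cR$, we may assume that it is integral over $\cR$. Write $u$ as the class of
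$G_1/G_0$, with $G_0,G_1$ in $\cS$ and $\ord G_0$ moderate. For some fixed $m$ and some
$\pi_1,\dots,\pi_m$ in $\cR$, we have
$$
G_1^m+\pi_1G_1^{m-1}G_0+\dots+\pi_mG_0^m\in\cN .
$$
This forces $\ord G_1\ge\ord G_0$. Dividing both series by $z^{\ord G_0}$, which keeps
them in $\cS$, we may assume that $G_0(0)\ne0$. Put
$\varphi=G_1/G_0=\sum c_jz^j\in\Q[[z]]$. Then \eqref{eqint} holds for every moderate $N$.

Let $J$ be any moderate positive integer and take $N=\lceil J^3\log B\rceil$ and
$G=G_0^{m-1}$. The series $G\varphi^i$, $0\le i<m$, are in $\cS$, so their first $N$
coefficients are bounded by a moderate $Y$. As $mNY^2$ is moderate, \eqref{eqN} holds.
Lemma \ref{lem21} gives a moderate $R$, \emph{independent of $J$}, such that
\begin{equation}\label{eqsparse}
c_0,\dots,c_{J-1}\in\Z \quad\text{and}\quad c_0^2+\dots+c_{J-1}^2\le3R^2 .
\end{equation}

The derivation $\theta=z\,d/dz$ preserves $\cS$, $\cN$ and $\cR$, so it acts on $\cA$
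and on $\cF$. Differentiating the minimal equation of $u$, we see that $\theta u$ is
algebraic over $\cF$. Choose a non-zero $\Delta$ in $\cR$ such that $\Delta\,\theta u$
is integral over $\cR$. The argument above applies to
$$
\Delta\,\theta\varphi=\Delta\,(G_0\,\theta G_1-G_1\,\theta G_0)/G_0^2 .
$$
It gives a moderate $R'$ such that, for every moderate $J$, the first $J$ coefficients
of $\Delta\,\theta\varphi$ have absolute value at most $R'$.

Let $\delta$ be the degree of $\Delta$ and let $\Delta_\nu z^\nu$ be its term of lowest
degree. Put $t_0=R'+3R^2\delta$ and $\psi=\sum_{j\le t_0}c_jz^j$. By \eqref{eqsparse},
the polynomial $\psi$ is in $\cR$. Suppose that $t=\ord(\varphi-\psi)$ is moderate, and
use the bounds above with $J=t+\delta+1$. Let $j\le t$ be an index with $c_j\ne0$. If
$c_i=0$ for $j-\delta\le i<j$, then the coefficient of $z^{j+\nu}$ in
$\Delta\,\theta\varphi$ is $\Delta_\nu\, j\,c_j$, and so $j\le R'$. Hence every index $j$
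in $(R',t]$ with $c_j\ne0$ is preceded, at distance at most $\delta$, by another index
$i$ with $c_i\ne0$. By \eqref{eqsparse}, at most $3R^2$ of the numbers $c_0,\dots,c_t$
are non-zero. Since $c_t\ne0$, we get $t\le t_0$, which is absurd.

Consequently $G_1-\psi G_0$ is in $\cN$, and $u=\psi$ belongs to $\cF$.
\end{proof}

In the next lemma, no bound is imposed on the coefficients of the polynomials $A_j$.

\begin{lemma}\label{lem22}
Let $G_1,\dots,G_T$ be series in $\cS$ whose classes in $\cA$ are linearly independent
over $\cF$. Let $A_1,\dots,A_T$ be polynomials in $\Z[z]$ of moderate degree, not all
zero. Then the order of $A_1G_1+\dots+A_TG_T$ is moderate.
\end{lemma}

\begin{proof}
Assume the contrary. Let $n$ be any moderate integer exceeding the degrees of the $A_j$,
and put $N=2Tn$. We look for a non-zero $\lambda$ in $\Z[z]$, of degree less than $N$,
such that in each of the series $\lambda G_j$ the coefficients of index
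$2N,\dots,2N+n-1$ vanish. These are $N/2$ linear equations in $N$ unknowns, with integer
coefficients bounded by a moderate number. By Siegel's lemma, there is a solution
$\lambda$ in $\cR$. We then have
$$
\lambda G_j\equiv p_j \pmod{z^{2N+n}},\qquad p_j\in\cR,\qquad \deg p_j<2N .
$$
The polynomial $\sum A_jp_j$ has degree less than $2N+n$. It is divisible by
$z^{2N+n}$, since the order of $\sum A_jG_j$ is not moderate. It is therefore zero.

Let $n$ vary, and consider all the vectors $(p_1,\dots,p_T)$ in $\cR^T$ obtained in this
way. They are orthogonal to $(A_1,\dots,A_T)$, so the determinant of any $T$ of them is
zero. Hence they span a proper subspace of $\cF^T$, and there is a non-zero vector
$(A'_1,\dots,A'_T)$ in $\cR^T$ orthogonal to all of them. For each $n$ as above, we get
$\lambda\sum A'_jG_j\equiv0\pmod{z^{2N+n}}$, and thus $\ord\sum A'_jG_j>n$. This order
is then not moderate, which contradicts the linear independence of $G_1,\dots,G_T$.
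\end{proof}

\section{Proofs of Theorems \ref{th5} and \ref{th2}}

Fix $r$ and $d$. Let $L\subset\C$ be a number field of degree at most $d$, and let
$\alpha\in L$ satisfy $|\alpha|=1/B$ and $h(\alpha)\le d\log B$. Recall that $L$ and
$\alpha$ depend on $k$. The elements of $L$ whose logarithmic height is moderate form a
field $\Omega$, which contains $\alpha$.

We shall use the following observation. Let $E=\sum e_nz^n$ be a series in $\Z[[z]]$ of
moderate order $\nu$, with $|e_n|\le B^{1/2}Q(n+1)^\kappa$ for some moderate $Q$ and
some fixed $\kappa$. Then its first term dominates at $\alpha$:
\begin{equation}\label{eqlead}
|E(\alpha)|\ge B^{-\nu}\Bigl(1-B^{1/2}Q(\nu+1)^\kappa\sum_{i\ge1}(i+1)^\kappa B^{-i}\Bigr)
\ge\frac12\,B^{-\nu}.
\end{equation}
Since $\nu\log B$ is moderate, $E(\alpha)$ is not negligible. In particular, evaluation
at $\alpha$ is an injective ring homomorphism from $\cR$ to $\Omega$. We use it to view
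$\Omega$ as an extension of $\cF$.

Observe also that $G(\alpha)$ is negligible when $G$ is in $\cN$. Furthermore, a
negligible number remains negligible when multiplied by $G(\alpha)$ with $G$ in $\cS$,
or by an element $x$ of $\Omega$, because $\log|x|\le d\,h(x)$.

\begin{proposition}\label{prop2}
Let $F_1,\dots,F_r$ be in $\cS$ and let $I\subset\cF[\mathbf X]$ be the ideal of
algebraic relations between their classes in $\cA$. If $P\in\Omega[\mathbf X]$ is such
that $P(\mathbf F(\alpha))$ is negligible, then $P$ belongs to $I\,\Omega[\mathbf X]$.
\end{proposition}

\begin{proof}
Put $\cB=\cF[\mathbf X]/I$, which is a subring of $\cA$. By Proposition \ref{prop1},
and since the characteristic is zero, the extension $\cA/\cF$ is regular. Hence
$\cA\otimes_\cF\Omega$ is an integral domain \cite[Chapter VIII, \S4]{La}, and so is
its subring
$$
\cB_\Omega=\cB\otimes_\cF\Omega=\Omega[\mathbf X]/I\,\Omega[\mathbf X].
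$$
Suppose that the class of $P$ in $\cB_\Omega$ is not zero, and let $e$ be the degree of
$P$.

Let $V_M$ be the image in $\cB_\Omega$ of the polynomials of degree at most $M$. For
large $M$, its dimension is a non-zero polynomial in $M$, so the ratio
$\dim V_{M-e}/\dim V_M$ tends to $1$. By counting minimal polynomials, we find
$\gamma=\gamma(d)$ such that, for all $H\ge0$, there are at most $\exp(\gamma(H+1))$
algebraic numbers of degree at most $d$ and logarithmic height at most $H$. Fix $M$
such that
\begin{equation}\label{eqcodim}
s:=\dim V_M-\dim V_{M-e}\le\frac T{4\gamma(d+2)},\qquad\text{where } T:=\dim V_M .
\end{equation}
Choose monomials $\mathbf X^{\mathbf a_1},\dots,\mathbf X^{\mathbf a_T}$ forming a basis
of $V_M$, and put $G_j=\mathbf F^{\mathbf a_j}$. The classes of $G_1,\dots,G_T$ in $\cA$
are linearly independent over $\cF$.

Let $W$ be the set of $(x_1,\dots,x_T)$ in $\Omega^T$ such that the class of
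$\sum x_j\mathbf X^{\mathbf a_j}$ lies in $P\,V_{M-e}$. As $\cB_\Omega$ is an integral
domain, $W$ is a subspace of codimension $s$. For such a vector, the polynomial
$\sum x_j\mathbf X^{\mathbf a_j}$ is the sum of a multiple of $P$ and of an
$\Omega$-linear combination of polynomials $P'(\alpha,\mathbf X)$, where
$P'\in\cR[\mathbf X]$ and $P'(z,\mathbf F)\in\cN$. Therefore
\begin{equation}\label{eqneg}
x_1G_1(\alpha)+\dots+x_TG_T(\alpha)\ \text{ is negligible for every } (x_1,\dots,x_T)\in W .
\end{equation}

Write $W$ as the set of common zeros of $s$ linear forms $\sum_j\omega_{ij}x_j$ with
coefficients in $\Omega$. Choose a moderate integer $n\ge T+\sum_{i,j}h(\omega_{ij})$.
There are at least $B^{nT/2}$ tuples $(A_1,\dots,A_T)$ of polynomials of degree less
than $n$ with integer coefficients in $[0,B^{1/2}]$. For each of them and each $i$, we
have
$$
h\Bigl(\sum_j\omega_{ij}A_j(\alpha)\Bigr)+1\le n+n\,h(\alpha)+\log(nTB^{1/2})+1
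\le(d+2)\,n\log B .
$$
By \eqref{eqcodim}, the vector formed by these $s$ numbers takes at most
$B^{s\gamma(d+2)n}\le B^{nT/4}$ values. Two tuples give the same vector. Their
difference is a non-zero tuple $(A_1,\dots,A_T)$ of integer polynomials, of degree less
than $n$ and with coefficients at most $B^{1/2}$ in absolute value, such that
$(A_1(\alpha),\dots,A_T(\alpha))$ lies in $W$.

Put $E=A_1G_1+\dots+A_TG_T$. By \eqref{eqneg}, the number $E(\alpha)$ is negligible. By
Lemma \ref{lem22}, the order of $E$ is moderate. This contradicts \eqref{eqlead}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th5}]
Suppose that the theorem is false for some $r,d,\eps$. For every $k\ge2$, choose a
counterexample with $c=1/k$ and $B_0=k$. We apply the above conventions to this
sequence. The number $B^c$ is moderate, so $F_1,\dots,F_r$ are in $\cS$ and $P$ is in
$\Omega[\mathbf X]$. Along $\cU$, the degree $e$ of $P$ is constant, and one of the
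assertions (i) and (ii) fails.

Under the assumption of (i), Proposition \ref{prop2} shows that $P$ is in
$I\,\Omega[\mathbf X]=I\otimes_\cF\Omega$. Hence $P$ is an $\Omega$-linear combination
of finitely many elements $P_i$ of $I$ of degree at most $e$, which we may take in
$\cR[\mathbf X]$. Let $Q\ge\log B$ be a moderate bound for their degrees in $z$ and
their coefficients. Then $Q\le B^\eps$. The orders of the series $P_i(z,\mathbf F)$ are
not moderate, so they exceed $Q^{1/\eps}$. Thus (i) holds.

Under the assumption of (ii), the number $\xi$ is in $\Omega$, and $P-\xi$ is in
$I\,\Omega[\mathbf X]$ by Proposition \ref{prop2}. Let $\Omega_0$ be the subfield of
$\Omega$ formed by the elements lying in $K$. It contains $\cF$ and the coefficients of
$P$. Put $\cB_0=\cB\otimes_\cF\Omega_0$. In $\cB_0\otimes_{\Omega_0}\Omega$ we have
$P\otimes1=1\otimes\xi$. Applying an $\Omega_0$-linear form on $\cB_0$ which maps $1$ to
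$1$, we see that $\xi$ is in $\Omega_0$. Thus (ii) holds as well, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Suppose again that, for every $k\ge2$, there is a counterexample with $c=1/k$ and
$B_0=k$. We use Section 2 with $B=b_1\cdots b_m$. Here $m$ depends on $k$. It is
moderate, since $2^m\le B$, and so is $H=\max h(\xi_i)$. The series $F=\sum a_nz^n$ is
in $\cS$. All the estimates below are uniform in $i$.

We first claim that a series $E$ in $\cS$ which vanishes at $1/b_1,\dots,1/b_m$ belongs
to $\cN$. Indeed, suppose that $\nu=\ord E$ is moderate and put $\rho=1-1/(\nu+m+3)$.
Since the first non-zero coefficient of $E$ is an integer, Jensen's formula gives
$$
\rho^{\nu+m}B\le\max_{|z|=\rho}|E(z)| .
$$
The right-hand side is moderate and $\rho^{\nu+m}\ge1/4$. This is impossible, and the
claim follows.

Let $n=\lceil 8dH+\log B\rceil$. By Siegel's lemma, applied to $2dn$ equations in $4dn$
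unknowns, there is a non-zero $A(z,X)$ in $\cR[X]$, with $\deg_XA<4d$ and $\deg_zA<n$,
such that $E=A(z,F)$ has order at least $2dn$. For some moderate $Q\ge1$, we have
$$
|E(1/b_i)|\le Q\,b_i^{-2dn}\quad\text{and}\quad
h\bigl(A(1/b_i,\xi_i)\bigr)\le n\log b_i+4dH+\log Q .
$$
A non-zero algebraic number $x$ of degree at most $d$ satisfies Liouville's inequality
$\log|x|\ge-d\,h(x)$. Since $n\log2>4dH+2\log Q$, we deduce that
$E(1/b_i)=A(1/b_i,\xi_i)=0$ for every $i$. By the claim, $E$ is in $\cN$, so the class
of $F$ is algebraic over $\cF$.

By Proposition \ref{prop1}, there are $A_0,A_1$ in $\cR$, with $A_1\ne0$, such that
$A_1F-A_0$ is in $\cN$. The numbers $A_1(1/b_i)\xi_i-A_0(1/b_i)$ are then negligible and
have moderate logarithmic height. By Liouville's inequality, they are zero. The claim,
applied to $A_1$, shows that $A_1(1/b_i)\ne0$ for some $i$. Hence $\xi_i$ is rational
and $(a_n)_{n\ge1}$ is eventually periodic, a contradiction.
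\end{proof}

\section{Proofs of Theorems \ref{th1}, \ref{th3} and \ref{th4}}

We now return to ordinary numbers and series. Only assertion (ii) of Theorem \ref{th5}
is needed.

\begin{proof}[Proof of Theorem \ref{th1}]
Let $c$ and $B_0$ be given by Theorem \ref{th5} for $r,d,\eps$. Choose $b_0\ge B_0$ such
that $\log b\le b^c$ for $b\ge b_0$. Suppose that $\xi$ is at distance at most
$\exp(-b^\eps)$ from a point $\sum a_nb^{-n}$ of $\cC_{b,\cD}$. Write
$a_n=\sum_jm_{n,j}w_j$ with $|m_{n,j}|\le b^c$, and put
$$
F_j=\sum_{n\ge1}m_{n,j}z^n,\qquad P=w_1X_1+\dots+w_rX_r,\qquad\alpha=1/b .
$$
Then $|P(\mathbf F(\alpha))-\xi|\le\exp(-b^\eps)$ and $h(w_j)\le\log b\le b^c$. Theorem
\ref{th5}, with $K=\Q$ and $L=\Q(\xi)$, shows that $\xi$ is rational, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
Assume that $\xi=\sum a_n\beta^{-n}$ is algebraic and put $L=K(\xi)$. Choose an integer
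$d$ exceeding $[L:\Q]$ and $h(\beta)/\log|\beta|$. Let $c$ and $B_0$ be given by Theorem
\ref{th5} for $r$, $d$ and $\eps=1$. Take $k$ large and write $g=g_k$, $N=N_k$,
$\alpha=\beta^{-g}$ and $B=|\beta|^g$. Then $B\ge B_0$ and $h(\alpha)\le d\log B$.

Cut $a_{N+1}a_{N+2}\dots$ into blocks of length $g$, numbered from $0$. Let
$w_{j,1}\dots w_{j,g}$ be the distinct words which occur as blocks, and put
$W_j=\sum_{l=1}^gw_{j,l}\beta^{-l}$. Let $F_j$ be the sum of the $z^i$ such that the
$i$-th block is the $j$-th word. If fewer than $r$ words occur, we take the remaining
$W_j$ and $F_j$ to be zero. Then $\xi=P(\mathbf F(\alpha))$, where
\begin{equation}\label{eqP}
P=\sum_{n=1}^Na_n\beta^{-n}+\beta^{-N}(W_1X_1+\dots+W_rX_r)\in K[\mathbf X].
\end{equation}
The coefficients of $P$ have logarithmic height $O(N+g)$. For $k$ large, these heights
and $h(\xi)$ are at most $B^c=|\beta|^{cg}$. By Theorem \ref{th5}, the number $\xi$ is
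in $K$.
\end{proof}

For Theorem \ref{th4}, we need to know that a word which is locally a factor of an
element of $X$ can be cut globally into substituted letters. We keep the notation of
Definition 2. Since $\sigma$ is primitive, $X$ is minimal, and there is an integer
$C_0\ge2$ such that every admissible word of length $C_0$ contains all the admissible
words of length $2$; see \cite[Chapter 1]{Fo}. Positions in a word are counted from $0$.

\begin{lemma}\label{lem41}
Let $g=q^j$ and $\ell=(C_0+1)g+1$. Let $w$ be a word of length at least $\ell$, all of
whose factors of length $\ell$ are images under $\tau$ of admissible words. Then there
is a residue $t$ modulo $g$ such that every factor of $w$ of length $g$ starting at a
position congruent to $t$ is of the form $\tau\sigma^j(x)$, for some letter $x$.
\end{lemma}

\begin{proof}
For a word $u$, let $\Phi(u)\subset\Z/g\Z$ be the set of residues of the positions at
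which $u$ occurs in the words $\tau\sigma^j(v)$, with $v$ admissible. By primitivity,
$\Phi(u)$ is not empty when $u$ is the image of an admissible word. Let $\Gamma$ be the
subgroup of $\Z/g\Z$ formed by the translations which preserve $\Phi(u_0)$ for every
word $u_0$ of length $g$.

We claim that, if $u$ has length $(C_0+1)g$ and $s,s'$ are in $\Phi(u)$, then $s'-s$ is
in $\Gamma$. Let $u_0$ have length $g$ and let $s_0$ be in $\Phi(u_0)$. Then $u_0$
occurs at a position congruent to $s_0$ in $\tau\sigma^j(xy)$, for some admissible word
$xy$. An occurrence of $u$ with residue $s$ covers the image under $\tau\sigma^j$ of an
admissible word of length $C_0$, and this word contains $xy$. Hence $u_0$ occurs in $u$
at a position congruent to $s_0-s$. Using an occurrence of $u$ with residue $s'$, we
see that $s_0+s'-s$ is in $\Phi(u_0)$. As $\Phi(u_0)$ is finite, the claim follows.

Let $u^{(i)}$ be the factor of $w$ of length $\ell$ starting at position $i$, and choose
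$t_i$ such that $i-t_i$ is in $\Phi(u^{(i)})$. The claim, applied to the overlap of
$u^{(i)}$ and $u^{(i+1)}$, shows that $t_{i+1}-t_i$ is in $\Gamma$. Hence $t_i-t_0$ is
in $\Gamma$ for every $i$. Let $u_0$ be a factor of $w$ of length $g$ starting at a
position congruent to $t_0$. It lies inside some $u^{(i)}$, so $t_0-t_i$ is in
$\Phi(u_0)$. Consequently $0$ is in $\Phi(u_0)$, and the lemma holds with $t=t_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th4}]
We may assume that $0<\xi<1$. Let $a_1a_2\dots$ be its $b$-ary expansion. As $X$ is
minimal and infinite, there is an integer $\rho$ such that no word in $X$ contains more
than $\rho$ consecutive equal digits. Hence a real number at distance less than
$b^{-\ell-\rho-1}$ from a point of $\cK$ has the same first $\ell$ digits as this point.

Let $r$ be the size of the alphabet of $\sigma$ and let $d$ be the degree of $\xi$. Let
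$c$ and $B_0$ be given by Theorem \ref{th5} for $r$, $d$ and $\eps=1$. We may assume
that $c\le1$. Put $C=2q(C_0+2)/c$. Let $N$ be large, and suppose that
$$
\dist(\{b^n\xi\},\cK)<N^{-C}\qquad\text{for } N\le n\le N^C .
$$
Let $g=q^j$ be the least power of $q$ such that $b^{cg}\ge N^2$. Put $B=b^g$ and
$\ell=(C_0+1)g+1$. Then $N^2\le B\le N^{2q/c}$, so that
$$
N^C\ge B^{C_0+2}\ge\max\{b^{\ell+\rho+1},\ N+(B+1)g\}.
$$
It follows that Lemma \ref{lem41} applies to the word $a_{N+1}\dots a_{N+(B+1)g}$.
There is thus an integer $N'$ in $[N,N+g)$ such that $a_{N'+1}\dots a_{N'+Bg}$ is a
concatenation of $B$ words taken from a set of at most $r$ words of length $g$.

Define $P$ by \eqref{eqP}, with $\beta=b$ and $N'$ in place of $N$, and define the $F_j$
as in the proof of Theorem \ref{th3}, using only these $B$ blocks. Then
$$
|P(\mathbf F(1/B))-\xi|\le B^{-B}\le e^{-B}.
$$
The coefficients of $P$ have logarithmic height at most $(N+2g)\log b$. For $N$ large,
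these heights and $h(\xi)$ are at most $N^2\le B^c$, and $B\ge B_0$. By Theorem
\ref{th5}, the number $\xi$ is rational. This contradiction completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} B. Adamczewski and Y. Bugeaud,
\emph{On the complexity of algebraic numbers I. Expansions in integer bases},
Ann. of Math. 165 (2007), 547--565.

\bibitem{AF} B. Adamczewski and C. Faverjon,
\emph{M\'ethode de Mahler : relations lin\'eaires, transcendance et applications aux
nombres automatiques}, Proc. London Math. Soc. 115 (2017), 55--90.

\bibitem{Be} F. Beukers,
\emph{A refined version of the Siegel--Shidlovskii theorem},
Ann. of Math. 163 (2006), 369--379.

\bibitem{Bo} E. Bombieri,
\emph{On $G$-functions}, in: Recent progress in analytic number theory, Vol. 2,
Academic Press, 1981, 1--67.

\bibitem{BE} Y. Bugeaud and J.-H. Evertse,
\emph{On two notions of complexity of algebraic numbers},
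Acta Arith. 133 (2008), 221--250.

\bibitem{BKLN} Y. Bugeaud, D. H. Kim, M. Laurent and A. Nogueira,
\emph{On the Diophantine nature of the elements of Cantor sets arising in the dynamics
of contracted rotations}, arXiv preprint, January 2020.

\bibitem{Ch} J.-L. Chabert,
\emph{Anneaux de Fatou}, Enseign. Math. 18 (1972), 141--144.

\bibitem{Fa} P. Fatou,
\emph{S\'eries trigonom\'etriques et s\'eries de Taylor},
Acta Math. 30 (1906), 335--400.

\bibitem{FM} S. Ferenczi and C. Mauduit,
\emph{Transcendence of numbers with a low complexity expansion},
J. Number Theory 67 (1997), 146--161.

\bibitem{Fo} N. Pytheas Fogg,
\emph{Substitutions in dynamics, arithmetics and combinatorics},
Lecture Notes in Math. 1794, Springer, 2002.

\bibitem{Ha} D. Harbater,
\emph{Galois covers of an arithmetic surface},
Amer. J. Math. 110 (1988), 849--885.

\bibitem{La} S. Lang,
\emph{Algebra}, revised third edition, Graduate Texts in Math. 211, Springer, 2002.

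\bibitem{LOW} F. Luca, J. Ouaknine and J. Worrell,
\emph{On the transcendence of a series related to Sturmian words},
arXiv preprint, 2022.

\bibitem{Mah} K. Mahler,
\emph{Some suggestions for further research},
Bull. Austral. Math. Soc. 29 (1984), 101--108.

\bibitem{MF} M. Mend\`es France,
\emph{Sur les d\'ecimales des nombres alg\'ebriques r\'eels},
S\'eminaire de Th\'eorie des Nombres de Bordeaux, 1979--1980.

\bibitem{Ph} P. Philippon,
\emph{Groupes de Galois et nombres automatiques},
J. London Math. Soc. 92 (2015), 596--614.

\bibitem{Sh} A. B. Shidlovskii,
\emph{Transcendental numbers}, de Gruyter Studies in Math. 12, de Gruyter, 1989.

\bibitem{St} R. Stephan,
\emph{The Evertse--Ferretti interval result for a set of weights, and the exponent $1/2$
in three complexity bounds}, arXiv:2611.16536 (2026).

\end{thebibliography}

\end{document}
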